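\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{con}[prop]{Conjecture}

\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\def\p{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Renormalized volume and Schottky uniformization]{Renormalized volume and Schottky uniformization of random Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a flow which decreases the renormalized volume to study the convex cocompact hyperbolic $3$-manifolds bounded by a Weil--Petersson random Riemann surface of large genus $g$. All of them have renormalized volume at least $(v_8-o(1))g$, where $v_8=3.66\ldots$. This answers a question of Maldacena in the negative. We also show that their limit sets have dimension greater than $1.27$, and that the surface is not uniformized by any classical Schottky group.\\

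Nous \'etudions, \`a l'aide d'un flot qui fait d\'ecro\^{\i}tre le volume renormalis\'e, les vari\'et\'es hyperboliques convexes cocompactes bord\'ees par une surface de Riemann al\'eatoire de grand genre $g$. Leur volume renormalis\'e vaut au moins $(v_8-o(1))g$, ce qui r\'epond n\'egativement \`a une question de Maldacena. De plus, leurs ensembles limites sont de dimension sup\'erieure \`a $1{,}27$, et aucun groupe de Schottky classique n'uniformise la surface.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemann surface is the conformal infinity of many hyperbolic $3$-manifolds, and the renormalized volume is a natural quantity by which to compare them. The simplest of them come from Schottky groups. Such a group is generated by $g$ M\"obius transformations which pair $2g$ disjoint closed Jordan domains, each sending the exterior of one domain onto the interior of its partner. It is \emph{classical} if the domains can be chosen to be round discs. By Koebe's retrosection theorem, every closed Riemann surface of genus $g\geq2$ is uniformized by a Schottky group. Two problems ask how well this group can be chosen. The first was raised as a question by Maldacena, see \cite{VP,CGS}.

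\begin{con}\label{c1}
Every closed Riemann surface of genus $g\geq2$ is the conformal infinity of a Schottky manifold of negative renormalized volume.
\end{con}

\begin{con}\label{c2}
Every closed Riemann surface of genus $g\geq2$ is uniformized by a classical Schottky group.
\end{con}

Fuchsian manifolds have renormalized volume zero. So Conjecture \ref{c1} says that the connected Fuchsian manifold bounded by $X\sqcup\bar X$ always has more volume than some pair of handlebodies. Vargas Pallete \cite{VP} and Cremaschi, Giovannini and Schlenker \cite{CGS} verified it for surfaces with enough short curves. Conjecture \ref{c2} is much older. Marden \cite{Ma} showed in 1974 that nonclassical Schottky groups exist, but a given surface has infinitely many Schottky uniformizations. The conjecture is known for real curves with real points and for surfaces with $g$ independent, sufficiently short curves; see \cite{Hi}. A related problem asks for a Schottky uniformization whose Poincar\'e series $\sum|\gamma'(z)|$ converges \cite{Bo}. Convergence forces the limit set to have dimension at most $1$. We will show that all three problems have a negative answer for most surfaces of large genus.

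We need some definitions. Let $X$ be a closed connected Riemann surface of genus $g\geq2$, with its hyperbolic metric of area $A=4\pi(g-1)$. A \emph{filling} of $X$ is an oriented convex cocompact hyperbolic manifold $M=\HH^3/\Gamma$ with $\Omega/\Gamma=X$, where $\Omega$ is the complement of the limit set $\Lambda$. Let $\rho$ be the length density of the Poincar\'e metric of $\Omega$, and $\nu_p$ that of the visual metric from $p\in\HH^3$. Put
$$b(p,z)=\log\frac{\nu_p(z)}{\rho(z)},\qquad U(p)=\max_{z\in\Omega}b(p,z).$$
Then $U$ descends to a proper $1$-Lipschitz function on $M$, with $|\nabla U|=1$ almost everywhere.

\begin{defi}
The renormalized volume of $M$ is
$$\V(M)=\lim_{t\to\infty}\Big(\vol\{U\leq t\}-A\int_0^t\cosh^2r\,dr\Big).$$
\end{defi}

This is the usual renormalized volume \cite{KS}, normalized as in \cite{BBB}. We say that a property holds \emph{with high probability} if its probability for the normalized Weil--Petersson volume on the moduli space $\mathcal M_g$ tends to $1$ as $g\to\infty$. Let $v_8=4G=3.6638\ldots$ be the volume of the regular ideal octahedron, $G$ being Catalan's constant. Our first result is a volume comparison, valid for fillings of any topology.

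\begin{thm}\label{main1}
Let $\epsilon>0$. With high probability, every filling $M$ of $X\in\mathcal M_g$ satisfies
$$\V(M)\geq(v_8-\epsilon)g.$$
\end{thm}

As a consequence we obtain:

\begin{thm}\label{main2}
With high probability, the limit set of every filling of $X\in\mathcal M_g$ has Hausdorff dimension greater than $1.27$.
\end{thm}

Our last result is:

\begin{thm}\label{main3}
With high probability, $X\in\mathcal M_g$ is not uniformized by any classical Schottky group.
\end{thm}

Thus Conjectures \ref{c1} and \ref{c2} fail in every sufficiently large genus. Theorem \ref{main2} also contradicts the statement, announced in the preprint \cite{Ho}, that every closed Riemann surface has a Schottky uniformization of dimension less than $1$.

The strategy for Theorem \ref{main1} resembles that of Hu, Ji and Shi \cite{HJS}. They bound a renormalized volume from below by running a flow along which it does not increase, and evaluating it in the limit. Their flow is the normalized Ricci--DeTurck flow. Ours moves the conformal infinity, and is a variant of the gradient flow which Bridgeman, Brock and Bromberg \cite{BBB} used for manifolds with incompressible boundary. On a handlebody such a flow cannot converge. However, if $X$ has large injectivity radius at most points, it converges locally after a time independent of $g$. The limit is a random packing of half-spaces, whose density we bound by a version of Miyamoto's inequality \cite{Mi}. This bound gives nothing where the limit is Fuchsian. There $X$ has an approximate involution, and we show that such surfaces are rare by counting triangulations. The comparison of such counts with the volume of $\mathcal M_g$ goes back to Guth, Parlier and Young \cite{GPY}; see also \cite{FKM}. Theorem \ref{main3} does not need the flow. It combines a second count with an upper bound for $\V$, which we derive from a theorem of Doyle \cite{Do}.

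Sect.~2 collects the basic estimates. In Sect.~3 we study the flow and its limit. Theorems \ref{main1} and \ref{main2} are proved in Sect.~4, and Theorem \ref{main3} in Sect.~5. We write $\kappa=v_8/4\pi=0.29156\ldots$. The letters $C$ and $c$ denote positive constants which may change from line to line and never depend on $g$.

\section{Basic Estimates}

Let $M$ be a filling of $X$. For $z\in\Omega$, let $E_t(z)$ be the unique point $p$ such that $b(p,\cdot)$ has a critical point of value $t$ at $z$. This is the Epstein map, and we write $E=E_0$.

Let $f:\DD\to\Omega$ be a holomorphic covering of a component. Its Schwarzian derivative descends to a quadratic differential $\phi$ on $X$, with pointwise norm $|\phi|$ and $\|\phi\|_1=\int_X|\phi|$. Let $m_f$ be the M\"obius map with the same $2$-jet as $f$ at $0$, and put $\Lambda_f=m_f^{-1}(\Lambda)$. In the chart $m_f$ we have $\rho(0)=2$, and $E(0)$ is the top of the hemisphere over $\DD$.

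Let $\hat\rho(z)\geq\rho(z)$ be the least Poincar\'e density at $z$ of a round disc in $\Omega$ containing $z$. Then
$$L(M)=\int_X\big(\hat\rho^2/\rho^2-1\big)$$
is the length of the bending lamination. Let $V_C(M)$ be the volume of the convex core. We use the following known results.

\begin{enumerate}
\item[(A)] (\cite{E,BBB}) If $t$ is large in terms of $\sup|\phi|$, then $\{U\leq t\}$ is compact and convex, and $\{U\leq t+r\}$ is its $r$-neighborhood. The map $E_t$ is a diffeomorphism from $X$ onto its boundary, with principal stretch factors $\cosh t\pm e^{-t}|\phi|$.
\item[(B)] (\cite{BBB}) $\V(M)\geq V_C(M)-\frac12L(M)$.
\item[(C)] (\cite{ZT,KS}) Under quasiconformal deformation of $M$, $\V$ is a smooth function on the Teichm\"uller space of $X$. Its differential is a fixed nonzero multiple of $\mu\mapsto\operatorname{Re}\int\phi\mu$.
\item[(D)] (\cite{He}) Let closed sets $\Lambda_i$ converge in the Hausdorff topology to a set $\Lambda$ with at least three points. Then $\rho_i\to\rho$ locally smoothly off $\Lambda$. It is elementary that also $\hat\rho_i\to\hat\rho$ off $\Lambda$, and that $\rho_i(z_i)\to\infty$ relative to the spherical metric when $z_i$ tends to $\Lambda$.
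\end{enumerate}

Since $\rho(z)=\nu_{E(z)}(z)\leq e^{d(E(z),q)}\nu_q(z)$, every $q\in\HH^3$ satisfies
\begin{equation}\label{area}
\area\{z\in\Omega:d(E(z),q)\leq R\}\leq4\pi e^{2R}.
\end{equation}
The covering $f$ is injective on the Euclidean disc of radius $\tanh(\frac12\inj_X)$. Hence Koebe's one-quarter theorem gives
\begin{equation}\label{koebe}
\hat\rho^2/\rho^2\leq16+16\sinh^{-2}(\tfrac12\inj_X).
\end{equation}
Accordingly we put
$$\tau(X)=\frac1A\int_X\sinh^{-2}(\tfrac12\inj_X).$$

\begin{lem}\label{planes}
Let $k\geq3$ planes $P_l$ bound disjoint open half-spaces, none of which contains $q$. Then $\sum_l\sinh d(q,P_l)\geq\sqrt{k(k-2)}$.
\end{lem}

\begin{proof}
In the hyperboloid model, let $e_l$ be the unit normal of $P_l$ pointing out of its half-space. Then $\sinh d(q,P_l)=\langle q,e_l\rangle$, and $\langle e_l,e_m\rangle\leq-1$ for $l\neq m$. So $e=\sum e_l$ satisfies $-\langle q,e\rangle^2\leq\langle e,e\rangle\leq k-k(k-1)$.
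\end{proof}

\begin{prop}\label{dim}
If $0<\beta<1$ and $\V(M)>\beta A/(1-\beta^2)$, then $\dim\Lambda>1+\beta$.
\end{prop}

\begin{proof}
Every point of $\{U=t\}$ has the form $p=E_t(z)$, where $z$ maximizes $b(p,\cdot)$. At such a $z$ the form $-\nabla_z^2b$ is nonnegative. Its trace with respect to $\rho$ is $e^{2t}+1$, because $\nu_p$ and $\rho$ have curvatures $1$ and $-1$. The image of $dE_t$ is tangent to the horosphere centered at $z$. On this tangent plane the mixed derivative $\p_p\p_zb$ is a similarity of ratio $e^t$. Differentiating $\p_zb(E_t(z),z)=0$, we get
$$|\det dE_t|=e^{-2t}\det(-\nabla^2_zb)\leq\cosh^2t.$$
Hence $\area\{U=t\}=A\cosh^2t-a(t)$ with $a\geq0$. By the coarea formula, $\V(M)=\vol\{U\leq0\}-\int_0^\infty a$.

Let $\lambda=1-\beta^2$. Put $y(t)=e^{-\beta t}/\cosh t$ for $t\geq0$ and $y(t)=1$ for $t\leq0$. An integration by parts gives $\int_0^\infty(y'^2-\lambda y^2)\cosh^2t\,dt=\beta$. Since $y\leq1$,
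$$\int_M|\nabla y(U)|^2-\lambda y(U)^2\leq-\lambda\vol\{U\leq0\}+\beta A+\lambda\int_0^\infty a=\beta A-\lambda\V(M)<0.$$
So the bottom $\lambda_0$ of the spectrum of $M$ is less than $1-\beta^2$. By Sullivan \cite{Su}, $\lambda_0=1-\max\{\dim\Lambda-1,0\}^2$.
\end{proof}

We turn to random surfaces. Call a sequence of sets $B_g\subset\mathcal M_g$ \emph{negligible} if there are $c,r>0$ such that, for large $g$, $B_g$ is covered by $g^{(2-c)g}$ Teichm\"uller balls of radius $r$. A bounded Teichm\"uller neighborhood of a negligible sequence is negligible.

\begin{lem}\label{random}
The probability of a negligible sequence tends to $0$. Moreover, $\tau(X)\to0$ in probability, and $\lim_{s\to0}\limsup_{g}\mathbb P(\sys X<s)=0$.
\end{lem}

\begin{proof}
Let $n=3g-3$. The Bers embedding centered at any point places Teichm\"uller space between the balls of radii $1$ and $3$ of a norm on $\mathbb C^n$. The Teichm\"uller metric is the Kobayashi metric. So on a ball of universal radius $r_0$ it is uniformly bi-Lipschitz to this norm. The Weil--Petersson norm is at most $C\sqrt g$ times the Teichm\"uller norm. Thus this ball has volume at most $(Cg)^n/n!\leq C^g$, and it is covered by $C^g$ balls of radius $r_0/2$. By iteration, a ball of radius $r$ has volume at most $C(r)^g$. The first claim follows, because $\vol\mathcal M_g\geq C^{-g}g^{2g}$ by \cite{ST}.

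By \cite{MP}, the number of primitive closed geodesics of length at most $R$ converges in law to a Poisson variable, whose mean is finite and tends to $0$ with $R$. This gives the last claim. If $\sys X\geq s$, the area of $\{\inj_X\leq R/2\}$ is at most $C(s,R)$ times that number. Hence $\tau(X)\to0$ in probability.
\end{proof}

\begin{lem}\label{count}
For every $K$ there is a $C$ with the following properties.
\begin{enumerate}
\item There are at most $C^gg^{b}$ graphs with at most $Kg$ vertices and edges, first Betti number at most $b$, and an ordering of the half-edges at each vertex.
\item There are at most $C^gg^{b}$ compact triangulated surfaces $\Sigma$ with at most $Kg$ triangles and $2b_0(\Sigma)-\chi(\Sigma)\leq b$. Here $\Sigma$ may be disconnected or nonorientable, and may have boundary.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut the edges outside a spanning forest. This leaves one of $C^g$ plane forests. Its $2b_1$ loose ends can be paired in at most $(2b_1)^{b_1}\leq C^gg^b$ ways.

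For (2), cone off the boundary circles and record the added triangles, at a cost of $C^g$. Delete the edges which cross a spanning forest of the dual graph. The remaining graph has first Betti number at most $b$. The surface is determined by this graph with its cyclic orders, a twist on each edge, and a triangulation of each complementary polygon.
\end{proof}

\section{Long-Time Behavior and Local Convergence of the Flow}

We first show that the flow reaches an almost critical point in a time independent of the genus.

\begin{prop}\label{flow}
For every $\delta\in(0,1)$ there are $T,\tau_0>0$ with the following property. Let $M$ be a filling of $X$ with $\V(M)\leq A$ and $\tau(X)\leq\tau_0$. Then some $Y$ within Teichm\"uller distance $T$ of $X$ has a filling $M'$ with
$$\V(M')\leq\V(M),\qquad\tau(Y)\leq\delta,\qquad\|\phi\|_1\leq\delta A.$$
\end{prop}

\begin{proof}
The Teichm\"uller norm is dual to $\|\cdot\|_1$. By (C) and a partition of unity, the open set $\{\|\phi\|_1>\delta A\}$ carries a smooth vector field $Z$ of norm at most $1$ with $d\V(Z)\leq-c_1\delta A$, where $c_1$ is universal. The Teichm\"uller metric is complete, so the flow line of $Z$ from $X$ exists until it leaves this set.

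Put $T=18/(c_1\delta)$. Every $Y$ within distance $T$ of $X$ is $C(T)$-bi-Lipschitz to $X$ by \cite{DE}. Hence $\tau(Y)\leq\delta$ if $\tau_0$ is small. By (B) and (\ref{koebe}), all fillings of such a $Y$ have $\V\geq-16A$. If the flow line stayed in the open set until time $T$, it would reach $\V\leq-17A$. So we can take $Y$ to be its exit point, or $Y=X$ if $X$ is not in the set.
\end{proof}

We next describe the limit objects. Let $\Lambda$ be a closed set whose complementary components are round discs, one of them being $\DD$. Let $P\cong\HH^2$ be the plane over $\p\DD$, and let $P_l$ be the planes of the other discs. Let $e$ and $e_l$ be their unit normals pointing away from the discs, and write $\langle e,e_l\rangle=-\cosh d_l$. For $x\in P$ put
$$u_l(x)=\frac{\langle x,e_l\rangle}{1+\cosh d_l},\qquad u=\min\{1,\inf_lu_l\}.$$
The point $q=x\cosh t+e\sinh t$ satisfies $\langle q,e\rangle<\langle q,e_l\rangle$ exactly when $\tanh t<u_l(x)$. So $0<\tanh t<u(x)$ describes the points inside the convex hull whose nearest plane is $P$. The volume of this region, per unit area of $P$, is
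$$F(u)=\int_0^{\artanh u}\cosh^2t\,dt=\frac12\Big(\artanh u+\frac u{1-u^2}\Big).$$
The next lemma extends Miyamoto's inequality \cite{Mi} to random packings.

\begin{lem}\label{packing}
Let $\Lambda$ be a random set of this kind, with law invariant under $\operatorname{Aut}(\DD)$. If $\Lambda\neq\p\DD$ almost surely, then $\EE F(u(x))\geq\kappa$ for every $x\in P$.
\end{lem}

\begin{proof}
The expectation does not depend on $x$, and we may assume that it is finite. Since $\Lambda\neq\p\DD$, we have
$$u_l>0,\qquad\nabla^2u_l=u_l\,g_P,\qquad|\nabla u_l|^2=u_l^2-\tanh^2(d_l/2).$$
A ball of given radius meets a bounded number of the planes. Thus $u>0$, $|\nabla u|\leq u$, and $\Delta u\leq2u$ in the sense of measures.

By Lemma \ref{planes}, $u\geq1/2$ wherever two of the $u_l$ attain the minimum, and $u\geq1/\sqrt3$ wherever three do. Hence the singular set of $u$ in $\{u<1/\sqrt3\}$ is a disjoint union of geodesic segments $I$. On each of them $u=u_I\cosh\sigma$, where $\sigma$ is arclength from the midpoint and $u_I\geq1/2$, and $u=1/\sqrt3$ at both ends. On $\{u<1/\sqrt3\}$ we have
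$$\Delta u=2u-\sum_Ic_I\,d\sigma|_I.$$
Here $c_I=|\nabla(u_l-u_m)|\leq2$ is constant along $I$, because $\nabla^2(u_l-u_m)$ vanishes there.

Let $\psi_0(v)=(\frac12\artanh v-\kappa)/v$. This function is increasing, $(v^2\psi_0)'=F-\kappa$, and $\psi_0(1/\sqrt3)>0$. Put $\psi(v)=\psi_0(\min\{v,1/\sqrt3\})$. The bounded vector field $\xi=\psi(u)\nabla u$ satisfies
\begin{equation}\label{div}
\operatorname{div}\xi\leq F(u)-\kappa-\sum_Ic_I\psi(u)\,d\sigma|_I.
\end{equation}

We claim that $\int_I\psi(u)\,d\sigma\geq0$. Substitute $\cosh\sigma=\sec\omega$, and define $\omega_I\leq\pi/6$ by $\cos\omega_I=\sqrt3u_I$. Then
$$\int_I\psi(u)\,d\sigma=\frac{\omega_I}{u_I}\int_0^1\Big(\artanh\frac{\cos\omega_I}{\sqrt3\cos(y\omega_I)}-2\kappa\Big)dy.$$
The integrand is decreasing in $\omega_I$. The integral vanishes for $\omega_I=\pi/6$, because
$$\int_0^{\pi/6}\artanh\frac1{2\cos\omega}\,d\omega=\frac12\int_0^{\pi/6}\log\frac{\tan(3\omega/2)}{\tan(\omega/2)}\,d\omega=\frac G3=\frac{\pi\kappa}3.$$
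Here we used $\int_0^{\pi/4}\log\tan=-G$ and $\int_0^{\pi/12}\log\tan=-2G/3$. This proves the claim.

Now take expectations in (\ref{div}). The vector field $\EE\xi$ is invariant, so it is zero. By the mass transport principle in $\HH^2$ \cite{BS}, the expectation of the last sum does not change if the mass on each $I$ is moved to its midpoint. So that expectation is nonnegative, and the lemma follows.
\end{proof}

To account for the case $\Lambda=\p\DD$, let $W_\eta\subset X$ be the set of images of the points $z=f(0)$ such that $\inj_X>1/\eta$ at $z$ and $\Lambda_f$ is at spherical Hausdorff distance less than $\eta$ from $\p\DD$.

\begin{prop}\label{limit}
For all $\alpha,\eta\in(0,1)$ there is a $\delta>0$ with the following property. If a filling $M$ of $Y$ satisfies $\tau(Y)\leq\delta$, $\|\phi\|_1\leq\delta A$ and $\area W_\eta\leq\alpha A$, then $\V(M)\geq(\kappa-\alpha)A$.
\end{prop}

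\begin{proof}
Consider a sequence of such fillings with $\delta\to0$. Since $\kappa<1$, it suffices by (B) to show that $L/A\to0$ and $\liminf V_C/A\geq(1-\alpha)\kappa$ along a subsequence.

The coverings $f$, taken modulo $\Gamma$, form the unit tangent bundle of $Y$. Choose $f$ at random for its $\operatorname{Aut}(\DD)$-invariant probability measure. On every compact subset of $\DD$, the mean $L^1$ norm of the Schwarzian of $f$ tends to $0$. Passing to a subsequence and using Skorokhod's theorem, we may assume that almost surely $m_f^{-1}f\to\mathrm{id}$ locally uniformly and $\Lambda_f\to\Lambda$. For $a\in\operatorname{Aut}(\DD)$ we then have $m_f^{-1}m_{f\circ a}\to a$. So the law of $\Lambda$ is invariant.

By Hurwitz's theorem, $\Lambda\cap\DD=\emptyset$. Also $\p\DD\subset\Lambda$, since otherwise the Schwarz lemma would eventually give $\rho(0)<2$. Hence $\hat\rho(0)/\rho(0)\to1$. By (\ref{koebe}) the functions $\hat\rho^2/\rho^2$ are uniformly integrable, so $L/A\to0$.

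By unfolding and (\ref{area}),
$$\frac1A\int_Y\int_{\{w\in\Omega:\,d(E(w),E(z))\leq R\}}\big(\hat\rho^2/\rho^2-1\big)(w)\,dw\,dz\leq4\pi e^{2R}\frac LA\to0.$$
By (D) and Fatou's lemma, almost surely $\hat\rho=\rho$ almost everywhere off $\Lambda$. The equality case of the Schwarz lemma shows that all complementary components of $\Lambda$ are round discs. The invariant event $\Lambda=\p\DD$ has probability at most $\alpha$, by the assumption on $W_\eta$. Conditioning on its complement, we get $\EE F(u)\geq(1-\alpha)\kappa$ from Lemma \ref{packing}.

At each point $q$ where $U$ is differentiable, $b(q,\cdot)$ has a unique maximizer $z(q)$, toward which $\nabla U$ points. The map $q\mapsto z(q)$ pushes the volume of the convex core to a measure of mass $V_C$ on $Y$. So, for a hyperbolic disc $B\subset\DD$ centered at $0$,
$$\EE\vol\{q\text{ in the convex hull}:z(q)\in f(B)\}\leq\area(B)\,V_C/A.$$
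In the limit, let $q$ lie over $x\in B$ at height $t$, with $0<\tanh t<u(x)$. Then $q$ is interior to the convex hull of $\Lambda$. On each disc, the maximum of $b(q,\cdot)$ is minus the distance from $q$ to the corresponding plane. So the unique global maximizer is $x\in\DD$. By (D), $q$ eventually belongs to the set above, read in the chart $m_f$. Fatou's lemma gives $\EE F(u)\leq\liminf V_C/A$.
\end{proof}

\section{Proof of the Volume Comparison}

It remains to show that $W_\eta$ is usually small. For $z=f(0)$ put $j(z)=m_f(\infty)$. This is the second endpoint of the geodesic from $z$ through $E(z)$, so $j$ commutes with $\Gamma$.

\begin{lem}\label{reflection}
For every small $\eta'$ there is an $\eta\in(0,\eta')$ with the following property. If $x\in W_\eta$ and $B=B(x,10)$, then $j$ induces a map $B\to X$, and $B\cup j(B)\subset W_{\eta'}$. Moreover, for $y,y'\in B$,
$$|d(jy,jy')-d(y,y')|\leq\eta',\qquad d(jjy,y)\leq\eta',\qquad d(jy,y)\geq1.$$
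\end{lem}

\begin{proof}
Work in the chart $m_f$ at a lift of $x$, and let $\eta\to0$. By (D), $j$ converges to the inversion in $\p\DD$, locally uniformly off $\p\DD$. A loop of bounded length in $\Omega$ through $jy$ lies in a round disc contained in $\Omega$. If $\gamma\neq1$ moved $jy$ a bounded distance in $\Omega$, then by equivariance it would move $y$ a bounded distance too. Hence $\inj_X(jy)\to\infty$. This proves everything except the last inequality.

If that inequality failed, we would have $d(jy,\gamma y)<1$ in $\Omega$ for some $\gamma\neq1$. Applying $j$ and $\gamma$ gives $d(y,\gamma^2y)<3$. Since $\Gamma$ has no torsion, this contradicts $\inj_X(y)\to\infty$.
\end{proof}

\begin{prop}\label{windows}
For every $\alpha>0$ there is an $\eta>0$ with the following property. For each $s>0$, the surfaces with $\sys X\geq s$ that have a filling with $\area W_\eta\geq\alpha A$ form a negligible sequence.
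\end{prop}

\begin{proof}
Fix a small $\epsilon>0$ and a small universal $\eta_0$. Obtain $\eta_{i+1}$ from $\eta_i$ by Lemma \ref{reflection}, and write $W^i=W_{\eta_i}$. Let $\eta=\eta_{3n+1}$, where $n>4\pi/\epsilon$. For some $1\leq i\leq3n-2$ we have $\area(W^i\setminus W^{i+3})\leq\epsilon g$.

We construct a net in two stages. Put $r=1/100$. As long as some $x\in W^{i+1}$ is at distance at least $2r$ from the points already chosen, pick $p\in B(x,r/2)$ and add both $p$ and $jp$. Let $\iota$ be the involution which exchanges these two points. By Lemma \ref{reflection}, $\iota$ changes distances less than $5$ by at most $3\eta_0$. It follows that the net stays $r$-separated.

There are boundedly many circles of radius at most $3r$ near $x$ which pass through three earlier points. So we may choose $p$ at a universal positive distance from all of them. This is the device of protection in \cite{BDG}. If $\eta_0$ is small, then no four points of the first stage lie within a universal distance $c_0$ of one circle of radius at most $5r/2$.

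In the second stage put $r(x)=\min\{\inj_X(x),1\}/100$. Add points $x$ at distance at least $2r(x)$ from the net for as long as possible. These points lie outside $W^{i+1}$. Take the Delaunay decomposition of the net, and cut its cells into triangles. There are at most $C(s)g$ triangles, and each is $C(s)$-bi-Lipschitz to an equilateral one. So the combinatorial type determines $X$, up to orientation, within Teichm\"uller distance $C(s)$.

Consider a triangle which meets $W^{i+3}$. All net points near it, or near its image under $j$, come from the first stage. Its circumradius is at most $2r$, and the other net points are at distance at least $c_0$ from its circumdisc. For small $\eta_0$, therefore, $\iota$ sends its vertices to those of another Delaunay triangle. Let $S$ be the union of all these triangles and their images, and let $S'$ be the union of the others. We regard both as abstract surfaces, glued only along edges. Then $\iota$ acts freely on $S$, and $\area S\geq\alpha A$.

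Each boundary edge of $S$ is a side of a triangle contained in $W^i\setminus W^{i+3}$. So there are $m\leq C\epsilon g$ such edges, with $C$ universal. The surface $\Sigma=(S/\iota)\sqcup S'$ has at most $2m+1$ components. By the Gauss--Bonnet formula,
$$2b_0(\Sigma)-\chi(\Sigma)\leq\frac{A-\frac12\area S}{2\pi}+Cm+2\leq(2-\alpha+C\epsilon)g+2.$$
We recover the triangulation of $X$ from $\Sigma$ by taking double covers of some components and then gluing $m$ pairs of edges. By Lemma \ref{count}, there are at most $C(s)^gg^{(2-\alpha+C\epsilon)g}$ combinatorial types. The constant in the exponent is universal, so we can choose $\epsilon$, and hence $\eta$, in terms of $\alpha$ alone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix a small $\alpha>0$. Take $\eta$ from Proposition \ref{windows}, then $\delta$ from Proposition \ref{limit}, and then $T$ and $\tau_0$ from Proposition \ref{flow}. Fix $s>0$. Suppose that $\sys X\geq s$, that $\tau(X)\leq\tau_0$, and that $X$ has a filling with $\V(M)<(\kappa-\alpha)A$.

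The flow gives a filling $M'$ of a surface $Y$ with $\V(M')<(\kappa-\alpha)A$. By Proposition \ref{limit}, $M'$ has $\area W_\eta>\alpha A$. By Wolpert's inequality, $\sys Y\geq e^{-2T}s$. So $X$ lies within distance $T$ of a negligible sequence. We conclude by Lemma \ref{random}, letting $g\to\infty$ and then $s\to0$, since $\kappa A=v_8(g-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For $\beta=0.27$ we have $\beta/(1-\beta^2)<0.2913<\kappa$. Apply Theorem \ref{main1} and Proposition \ref{dim}.
\end{proof}

\section{Proof of the Nonexistence of Classical Uniformizations}

Throughout this section $\Gamma$ is a classical Schottky group, $\sys X\geq s$, and constants may depend on $s$. The plan is to cut a triangulation of $M$ into pieces of total size $O(g)$ which lift to $\HH^3$. The pieces are assembled along a graph with about $g$ independent cycles. This leaves about $g^g$ possibilities, while $\mathcal M_g$ has volume about $g^{2g}$.

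Doyle \cite{Do} proved that the limit sets of all classical Schottky groups have dimension at most a universal constant less than $2$. By Proposition \ref{dim}, $\V(M)\leq Cg$. Nehari's inequality on embedded discs gives $|\phi|\leq C$. Fix $t_0=t_0(s)$ as in (A) and put $N_k=\{U\leq t_0+k\}$. A tilde will denote the preimage in $\HH^3$. By (A), the set $\tilde N_k$ is convex, $\p N_k$ is $C(k)$-bi-Lipschitz to $X$, and
\begin{equation}\label{volume}
\vol N_k\leq C(k)g.
\end{equation}

By (\ref{area}), a ball of bounded radius contains a bounded number of points of each orbit $\Gamma E(z)$. So the injectivity radius of $M$ is bounded below near $\p N_0$. Fix a sufficiently small Margulis constant, and remove from $N_0$ the Margulis tubes of radius at least $1$. The resulting manifold with boundary has bounded geometry. It therefore has a triangulation $\T$ by simplices of diameter at most $1$ which are $C$-bi-Lipschitz to standard ones. The complex $\T$ has bounded degree and at most $Cg$ simplices, and a unit ball of $\HH^3$ contains at most $C$ vertices of $\tilde\T$. Its boundary component of genus $g$ determines $X$, up to orientation, within Teichm\"uller distance $C$.

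Lift $\Gamma$ to $SL(2,\mathbb C)$, and let $V=\mathbb C^2$ be the associated local system. Loxodromic elements do not have the eigenvalue $1$, so the tubes and their boundary tori are acyclic for $V$. Since $N_0$ is a handlebody,
\begin{equation}\label{homology}
\dim H_1(\T;V)=\dim H_1(N_0;V)=2g-2.
\end{equation}

Let $\Pi$ be the fundamental polyhedron bounded by the planes over the $2g$ circles. We call its translates \emph{tiles}, and the translates of its faces \emph{walls}. Put $\theta_0=1/10$, and for $q\in\Pi$ put
$$\theta(q)=\min\Big\{\theta_0,\ \min_{P\neq P'}\big(\sinh d(q,P)+\sinh d(q,P')\big)\Big\},$$
where $P,P'$ run over the faces. We transport $\theta$ to the other tiles by $\Gamma$. The function $\log\theta$ is $1$-Lipschitz on $\Pi$, and $\vol(\Pi\cap B(q,1))\geq c\theta(q)$. Call $q$ \emph{thick} if $\theta(q)=\theta_0$.

By Lemma \ref{planes}, the set $\{\theta<\theta_0\}$ is a disjoint union of \emph{slabs}, each of which meets only two faces. A slab meets such a face $P$ in a round \emph{thin disc}. On this disc, $\theta$ is a multiple of the hyperbolic cosine of the distance to the center. The normal segment to $P$ at $x$ stays in $\Pi$ for a length at least $c\theta(x)$, and at most $C\theta(x)$ if $x$ is not thick. So (\ref{volume}) gives
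\begin{equation}\label{weight}
\sum_P\int_{P\cap\tilde N_k}\theta\leq C(k)g.
\end{equation}

A point $x$ of a wall $P$ is \emph{$w$-wide in $N_k$} if $P\cap B(x,w)\subset\tilde N_k$.

\begin{lem}\label{wide}
Given $k$, $R$ and $\epsilon$, there is a $w$ such that at most $\epsilon g$ vertices of $\T$ lie within distance $R$ of a point which is $w$-wide in $N_k$.
\end{lem}

\begin{proof}
Let $a$ be large, and let $P^a$ be the set of points of the face $P$ which are $(a-1)$-wide in $N_{k+2}$. We first show that
\begin{equation}\label{layer}
\sum_P\int_{P^a}\min\{\theta,e^{-a}\}\leq C(k)e^{-7a/6}g.
\end{equation}
Move the points of $P^a$ with $\theta<\theta_0e^{-2a/3}$ radially outward in their thin discs, by the distance $2a/3$. This map is injective, has image in $\tilde N_{k+2}$, and expands the measure $\theta\,dx$ by at least $\frac12e^{4a/3}$. By (\ref{weight}), these points contribute at most $C(k)e^{-4a/3}g$.

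Let $P^*$ be the rest of $P^a$, and let $x\in P^*$. By the law of cosines, each thin disc meets the circle of radius $a-1$ about $x$ in an arc of angle at most $Ce^{-a/6}$. The thin discs are open and disjoint, so the thick points are $Ce^{-a/6}$-dense in angle on this circle. Their convex hull therefore contains $B(x,a/6-C)$. By (\ref{weight}), the thick points of $P\cap\tilde N_{k+2}$ are covered by $n_P$ unit discs, with $\sum n_P\leq C(k)g$. The centers of these discs span a polygon of area at most $\pi n_P$, which contains the $(a/6-C)$-neighborhood of $P^*$. The isoperimetric inequality in $\HH^2$ gives $\area P^*\leq Ce^{-a/6}n_P$. This proves (\ref{layer}).

Now let $y$ be $(a+4)$-wide in $N_k$ on a wall $P$. Let $q$ lie within $e^{-a}$ of $P\cap B(y,1)$. The perpendicular from $q$ to $P$ meets the boundary of the tile of $q$ at a point $q'$ of a wall $P'$. Since $P'$ does not cross $P$, the disc $P'\cap B(q',a)$ stays within distance $2$ of $P$. So $q'$ is $a$-wide in $N_{k+2}$. By (\ref{layer}), all such points $q$ fill a volume at most $C(k)e^{-7a/6}g$ in $M$. Each vertex in the statement has a volume at least $ce^{-a}$ of them within distance $R+2$ in $\HH^3$. So there are at most $C(k,R)e^{-a/6}g$ such vertices.
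\end{proof}

\begin{lem}\label{dense}
Given $\epsilon$, there is an $R$ such that all but $\epsilon g$ vertices of $\T$ lie within distance $R$ of a point whose distance from every wall exceeds $1/2$.
\end{lem}

\begin{proof}
The boundary circles of the walls project to disjoint simple closed curves in $X$. Each circle has limit points on both sides. So, in the chart $m_f$ at any of its points, its spherical radius is at least $c$. Hence the curves have geodesic curvature at most $C$, and two arcs of them at distance at most $10\delta$ make an angle at most $C\sqrt\delta$.

Fix a small $\delta=\delta(s)$, and let $O\subset X$ be the set of points at distance at least $\delta$ from the curves. Averaging the tangent lines of the curves, we get a line field on $X\setminus O$ with bounded covariant derivative. Up to sign, its connection form is a bounded primitive of the area form. So $O\neq\emptyset$, and by Stokes' theorem $v(r)=\area\{d(\cdot,O)>r\}$ satisfies $v\leq-Cv'$. Thus $v(r)\leq Ae^{-cr}$.

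In the chart $m_f$ at a lift $z$ of a point of $O$, a disc of radius $c$ about $0$ misses all the circles. The half-space over it misses all the walls, so it contains a point of the required kind within distance $C$ of $E(z)$. Hence, for any $w$, the lemma holds for the vertices within distance $w+1$ of $\p N_0$. Any other vertex is either at distance more than $1/2$ from the walls, or within distance $1$ of a point which is $w$-wide in $N_0$. We choose $w$ by Lemma \ref{wide}.
\end{proof}

The next lemma separates the thick points from the very thin ones by removing a sparse set.

\begin{lem}\label{cut}
Given $k,w\geq1$ and $\epsilon>0$, there are $\theta_1,\tau_0>0$ with the following property. If $\tau(X)\leq\tau_0$, there is a union $Z\subset\p N_k$ of at most $\epsilon g$ sets of diameter at most $C(k)$ such that the following holds. Every path in the closure of a thin disc which stays in $\tilde N_{k-1}$, and runs from $\{\theta>\theta_0/2\}$ to $\{\theta<\theta_1\}$, contains a point which is $w$-wide in $N_k$ or lies within distance $3w$ of $\tilde Z$.
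\end{lem}

\begin{proof}
Here constants may depend on $k$, and it suffices to use $C\epsilon g$ sets.

\emph{Step 1: heights and gaps.} Consider a thin disc in a face $P$ which contains such a path, and let $K=P\cap\tilde N_k$. This set is compact and convex. Let $o$ be an interior point of $K$, very close to the point of $K$ nearest to the center of the disc. Let $S$ be the largest circle about $o$ within which $\theta\leq\theta_0/2$, and let $r$ be its radius. Define the \emph{height} of $p$ to be $r-d(o,p)$. On the part of $K$ in the thin disc, $-\log\theta$ differs from the height by a bounded amount. So it suffices to block the paths in $K$ from $S$ to some bounded height. By decreasing $\theta_1$ at the end, we may assume that $r$ is large compared with all constants chosen below.

Parametrize the directions at $o$ by arclength $\sigma$ on $S$. Let $a(\sigma)$ be the point of $\p K$ in the direction $\sigma$, and let $h(\sigma)$ be its height. A \emph{gap} is a component of $\{h>0\}$. By convexity, $h\leq\ell$ on a gap of length at most $\ell$. The ends of gaps lie in $K$ and have $\theta\geq c$. So by (\ref{weight}) there are at most $Cg$ gaps longer than $1$, in all thin discs together.

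Choose $m$ with $(1-\epsilon^2)^{m/3}\leq\epsilon$. Identify $\p\tilde N_k$ with $\Omega$, and choose $D$ so that points at distance at least $D$ in $\HH^3$ are more than $2$ apart in $\Omega$. For $\ell\geq1$ put $H=\ell+3mD$, and let $\lambda=\lambda(\ell)$ be a large multiple of $e^{H+2w+D}$. By the pigeonhole principle we can choose $\ell$, bounded in terms of $s,k,w,\epsilon$, so that at most $\epsilon g$ gaps have length in $(\ell,6m\lambda]$.

If $h\leq H$ everywhere, all points of height $H+w$ are $w$-wide and there is nothing to block. Otherwise, remove from $S$ the gaps longer than $\ell$, and call the remaining components \emph{blocks}. There are at most $Cg$ blocks in all. Say that a pair of points of $\p K$ \emph{closes} a block $J$ if every path in $K$ from $J$ to height $H+2w$ contains a point which is $w$-wide or lies within $3w$ of the pair. We need a closing pair in $\tilde Z$ for every block.

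\emph{Step 2: closing pairs.} Let $\ell\leq t\leq H$, and let $[\sigma_-,\sigma_+]$ be the component of $\{h\leq t\}$ containing $J$. Then $a(\sigma_-)$ and $a(\sigma_+)$ close $J$. Indeed, join them radially to the arc of height $t+w$ over $[\sigma_-,\sigma_+]$. The resulting crosscut separates $J$ from height $H+2w$ in $K$. The sector of heights at least $t$ over $[\sigma_-,\sigma_+]$ lies in $K$. A disc of radius $w$ centered on the arc either lies in this sector or meets one of its radial sides. In the second case its center is within $3w$ of $a(\sigma_\pm)$.

There is a second way to finish the crosscut on either side. Let $I\subset[\sigma_-,\sigma_+]$ be an interval of length $\lambda$ in the long gap next to $J$ on that side. Let $a_I$ be a highest point of $\p K$ over $I$, and let $t_I$ be its height. From the arc, go radially over the midpoint of $I$ to height $t_I+w$. Then go at constant height to the ray of $a_I$, and then radially to $a_I$. By the choice of $\lambda$, the first segment consists of $w$-wide points. As before, every other point is $w$-wide or lies within $3w$ of $a_I$. So $a_I$ can replace $a(\sigma_\pm)$.

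Suppose that both long gaps next to $J$ are longer than $6m\lambda$. Let $t_\pm$ be the maxima of $h$ on their initial segments of length $2m\lambda$. One of the three thirds of $(\ell,H]$ contains neither $t_-$ nor $t_+$. In it choose $m$ levels $t$, spaced $D$ apart. On a side where $t_\pm$ is above these levels, take the $m$ points $a(\sigma_\pm)$. On a side where it is below them, take the points $a_I$ for $m$ intervals of the initial segment, spaced $\lambda$ apart. We obtain $m$ closing pairs. On each side the $m$ points are at least $D$ apart. They lie on an arc of $\p K$ of bounded diameter, which by convexity has length in $\Omega$ at most some $\ell_*=\ell_*(s,k,w,\epsilon)$.

\emph{Step 3: a random choice.} Partition $X$ into cells of diameter at most $1$ and area at least $c$. Put into $Z$ all cells which meet $\{\inj_X\leq3\ell_*+2\}$. For small $\tau_0$ there are at most $\epsilon g$ of them. Put each other cell into $Z$ independently with probability $\epsilon$.

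Each arc found in Step 2 either lies in cells of the first kind, or has its $m$ points in different cells. So at least $m/3$ of the $m$ pairs depend on disjoint sets of random cells. The probability that no pair lies in $\tilde Z$ is therefore at most $\epsilon$. For each block where this happens, and for each block next to a gap of length in $(\ell,6m\lambda]$, add one closing pair to $Z$. The expected number of sets used is at most $C\epsilon g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix $s$ and a small $\epsilon$. Take $R$ from Lemma \ref{dense}, and put $k=R+2$. Take $w$ from Lemma \ref{wide} for the distance $3R+2$. Apply Lemma \ref{cut} with a parameter so small that at most $\epsilon g$ vertices lie within $3R+2+3w$ of $Z$, and assume that $\tau(X)\leq\tau_0$. From the $2$-skeleton of $\T$, delete the open stars of these vertices and of the exceptional vertices of Lemmas \ref{wide} and \ref{dense}. Call the result $\T'$. We have deleted at most $C\epsilon g$ simplices, where $C$ depends only on $s$. By (\ref{homology}),
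\begin{equation}\label{homology2}
\dim H_1(\T';V)\leq2g+C\epsilon g,\qquad b_0(\T')\leq1+C\epsilon g.
\end{equation}

Move the vertices of $\tilde\T'$ equivariantly to the points given by Lemma \ref{dense}, chosen in general position. Extend by geodesic simplices to an equivariant map $\Phi:\tilde\T'\to\tilde N_R$. The preimage of the walls meets each triangle in disjoint arcs joining different sides. Its components descend to finitely many two-sided tracks in $\T'$, in the sense of Dunwoody \cite{Du}. The tracks cut $\T'$ into regions. Each region lifts to $\tilde\T'$, where $\Phi$ maps it into a single tile.

Call a region \emph{essential} if it contains a vertex of $\T'$ or a hexagonal piece of a triangle. The image of an essential region contains a thick point. This is clear for a vertex. A hexagon meets three faces of its tile, so it cannot lie in a slab. Every other region is a product of a track with an interval.

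We claim that $\theta\geq\theta_1/2$ on the image of an essential region. Otherwise the image contains a path in the closure of one slab from $\{\theta=\theta_0\}$ to $\{\theta<\theta_1/2\}$. Project this path to a face of the slab. This moves points by at most $\theta_0$, and changes $\theta$ by a factor less than $2$. By Lemma \ref{cut}, the projection contains a point which is $w$-wide or lies within $3w$ of $\tilde Z$. That point is within $3R+2$ of a vertex of $\tilde\T'$, contrary to the definition of $\T'$. The claim follows.

Each segment of an edge which belongs to an essential region thus accounts for a volume at least $c\theta_1$ of its tile, near the image of the edge. Different segments of one edge lie in different tiles. Hence the essential regions have at most $Kg$ cells in total, where $K=K(s,\epsilon)$.

Collapse the product regions. This expresses a subdivision of $\T'$ as the union of the essential regions, glued in pairs along their boundary tracks. Let $\mathcal G$ be the dual graph of this decomposition. Regions and tracks are connected, and their fundamental groups have trivial image in $\Gamma$. So $V$ is pulled back from $\mathcal G$, and $H_1(\T';V)\to H_1(\mathcal G;V)$ is onto. Since $\dim H_1(\mathcal G;V)\geq-2\chi(\mathcal G)$, (\ref{homology2}) gives
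$$b_1(\mathcal G)\leq(1+C\epsilon)g.$$

We can now count, with $C'$ depending on $s$ and $\epsilon$. An essential region with $n$ cells is connected, and its lift has at most one cell in each open simplex of $\tilde\T$. So it maps to the Cayley graph of a fixed cocompact lattice of $\HH^3$, with bounded multiplicity and bounded stretch. Following a spanning tree, we see that it has one of at most $C^n$ combinatorial types. An isomorphism between two given connected tracks with $n$ cells can be chosen in at most $C^n$ ways. By Lemma \ref{count}, the graph $\mathcal G$, with an ordering of the tracks around each region, can be chosen in at most $C'^gg^{(1+C\epsilon)g}$ ways. The sizes and types of the regions, the gluing maps, and the record of which cells come from the subdivision contribute a further factor $C'^g$. Finally, we recover $\T$ from $\T'$ by adding at most $C\epsilon g$ simplices and filling in the tetrahedra. This can be done in at most $C^gg^{C\epsilon g}$ ways.

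Altogether $\T$ has one of at most $C'^gg^{(1+C\epsilon)g}$ combinatorial types, where $C$ depends only on $s$. Choose $\epsilon$ with $C\epsilon<1/2$. Then the surfaces with $\sys X\geq s$ and $\tau(X)\leq\tau_0$ which have a classical uniformization form a negligible sequence. Lemma \ref{random} completes the proof.
\end{proof}

\end{document}
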